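# The Hawking and Penrose singularity theorems for Hölder continuous Geroch–Traschen metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the singularity theorems of Hawking and Penrose for globally hyperbolic metrics in $C^{0,\alpha}_{\rm loc}\cap H^1_{\rm loc}$, for every $\alpha>0$, under distributional energy conditions. No bound on the Riemann tensor is assumed. In Penrose's theorem the metric is taken to be Lipschitz near the trapped surface only. In particular, we obtain Penrose's theorem for Lipschitz metrics. The main step is the Ricci index inequality along every individual timelike maximiser.

## 1. Introduction

Geroch and Traschen [GeT] identified $L^\infty\cap H^1$ as the natural class of metrics with distributional curvature. Nigsch and Vickers [NV] showed that, for continuous metrics in this class, their nonlinear distributional geometry produces the same curvature. A basic open question is whether an energy condition on this distribution still focuses geodesics and forces singularities (see [KRSV, §1]).

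The best previous results are as follows.

* Both theorems hold for $C^{1,1}$ metrics [KSSV, KSV] and for $C^1$ metrics [G].
* Hawking's theorem holds for Lipschitz metrics [CGHKS]. That paper leaves the Lipschitz Penrose theorem open. It also describes focusing along a single geodesic as particularly difficult at that regularity.
* Hawking's theorem holds for $g\in W^{1,p}$ with $\mathrm{Riem}\in L^p$ and $p>2n$ [KRSV]. Such metrics are $C^1$ after a change of atlas.
* There are synthetic versions [CM, CMM], which assume optimal-transport energy conditions. The timelike synthetic condition has been derived from the distributional one for Lipschitz metrics [BS].

### Setting

Throughout, $M$ is a connected smooth $n$-manifold and $g$ is a time-oriented Lorentzian metric of signature $(-+\dots+)$ with
$$g\in C^{0,\alpha}_{\rm loc}\cap H^1_{\rm loc}\qquad\text{for some }\alpha\in(0,1).$$
This class contains $W^{1,p}_{\rm loc}$ for all $p>n$. It also contains the vacuum waves $-2\,du\,dv+a^2(e^{2w}dx^2+e^{-2w}dy^2)$ with $w(u)\in H^1$ and $a''=-a\,w'^2$. In general these lie in no $W^{1,p}$ with $p>2$.

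We write $|V|=|g(V,V)|^{1/2}$. The norm $\|V\|$ is that of a complete background Riemannian metric, or the Euclidean norm in a chart. Causal curves are future directed and locally Lipschitz, and $L$ is Lorentzian length.

Maximisers of $L$ have regular $C^1$ parametrisations (Lemma 1). A *timelike geodesic* is a locally maximising $C^1$ curve with $g(\gamma',\gamma')$ a negative constant. A unit-speed timelike geodesic $\gamma:[0,b)\to M$ with $b<\infty$ has *infinite blueshift* if it stays in a compact set and $\|\gamma'(s)\|\to\infty$ as $s\to b$. Such a geodesic cannot be continued as a geodesic, so it is incomplete.

We sometimes use the following extra condition, which every Lipschitz metric satisfies.

**(R)** There is a smooth timelike vector field $\mathcal T$ with $\mathcal L_{\mathcal T}g\in L^\infty_{\rm loc}$.

**Energy conditions.** Let $\mathcal O\subset TM$ be an open set of future timelike vectors and let $\kappa:\mathcal O\to\mathbb R$ be continuous. We say $\mathrm{Ric}\ge\kappa$ *on* $\mathcal O$ if $\mathrm{Ric}(X,X)\ge\kappa(X)$ as distributions for every smooth local field $X$ with values in $\mathcal O$.

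* The *strong energy condition* is $\mathrm{Ric}\ge0$ on all future timelike vectors.
* The *null energy condition* is Graf's [G], which we need only for timelike fields. For each compact $\mathcal K\subset TM\setminus0$ and each $\delta>0$ there is $\delta'>0$ such that $\mathrm{Ric}(X,X)\ge-\delta$ for every smooth local timelike field $X$ with values in $\mathcal K$ and $|X|<\delta'$.

**Expansion.** A $C^1$ function $t$ is *temporal* if $dt$ is timelike and $t$ increases to the future. Suppose also $t\in H^2$. Let $N$ be the future unit normal of its slices, and let $K=g(\nabla_\cdot N,\cdot)$ be their second fundamental form. For a vector field $V$ set
$$B(V)=V(t)\operatorname{div}V-dt(\nabla_VV),\qquad \theta(V)=B(V)/V(t).$$
Then $B(wV)=w^2B(V)$ for functions $w$. If $V=N+e$ with $e$ tangent to the slices, and $\operatorname{div}_t$ is the divergence within a slice, then
$$\operatorname{div}V=\operatorname{tr}K+\operatorname{div}_te+g(\nabla_NN,e),\qquad dt(\nabla_VV)=N(t)\big(K(e,e)+g(\nabla_NN,e)\big).$$
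Hence
$$\theta\big(w(N+e)\big)=w\big(\operatorname{div}_te+\operatorname{tr}K-K(e,e)\big).\tag{1}$$
So $\theta(N)$ is the mean curvature of the slices. For null normals of hypersurfaces within the slices, $\theta$ is the usual null expansion. As in [CGHKS, KRSV], bounds on these quantities are imposed almost everywhere in a neighbourhood.

### Results

**Theorem A (Hawking).** *Assume the strong energy condition, and let $\beta>0$. Let $\Sigma$ be a Cauchy hypersurface. Suppose that near each of its points $\Sigma$ is the zero set of a temporal function $t\in C^{1,\alpha}\cap H^2$ with $\theta(N)\le-\beta$ a.e. on $\{t>0\}$. Then at least one of the following holds.*

1. *Every causal curve starting on $\Sigma$ has length at most $(n-1)/\beta$.*
2. *A timelike geodesic leaving $\Sigma$ orthogonally has infinite blueshift at a proper time $b\le(n-1)/\beta$.*

*Under* (R), *alternative 1 holds.*

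Let $n\ge3$. We call a compact codimension-two submanifold $S$ *trapped* if:

* $g$ is Lipschitz near $S$;
* $S=\{t=r=0\}$ for smooth functions $t,r$ near $S$, with $t$ temporal and $dt\wedge dr\ne0$;
* for some $\beta>0$, the null normals $k_\pm=|Dr|N\pm Dr$ satisfy $\theta(k_\pm)\le-\beta$ a.e. near $S$.

Here $Dr$ is the gradient within the slices. For $C^1$ metrics this is the usual notion of a two-sided closed trapped surface.

**Theorem B (Penrose).** *Let $(M,g)$ have a noncompact Cauchy hypersurface, satisfy the null energy condition, and contain a trapped surface $S$. Then at least one of the following holds.*

1. *There are timelike geodesics $c_m:[0,b_m]\to M$ with $\limsup b_m\le(n-1)/\beta$ such that $c_m'(0)$ converges to $k_+$ or $k_-$ at a point of $S$, while $c_m'(b_m)$ leaves every compact subset of $TM\setminus0$.*
2. *Some timelike geodesic has infinite blueshift.*

*Under* (R), *alternative 1 holds, and a subsequence of the $c_m$ converges in $C^1_{\rm loc}$ to a future inextendible null curve $c:[0,b)\to M$ with $b\le(n-1)/\beta$. If $g$ is locally Lipschitz, then $c$ solves the geodesic equation in Filippov's sense, so $(M,g)$ is future null geodesically incomplete.*

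Both theorems follow from a focusing inequality. *Initial data* at a point $p$ consist of a temporal function $t$ with $t(p)=0$ and a function $u_0$, both defined near $p$, of one of two types:

* **(I)** $u_0=0$ and $t\in C^{1,\alpha}\cap H^2$;
* **(II)** $t$ and $u_0$ are smooth, and $g$ is Lipschitz near $p$.

Put $\Sigma=\{t=0\}$. Let $Z$ be the future unit timelike field with $-g(Z,\cdot)=du_0$ on $\ker dt$. For type (I), $Z=N$.

**Theorem C (index inequality).** *Let $\gamma:[0,T]\to M$ be a unit-speed $C^1$ timelike curve, and let $\mathrm{Ric}\ge\kappa$ on a neighbourhood $\mathcal O$ of $\gamma'([0,T])$. For $\chi\in H^1(0,T)$ with $\chi(T)=0$ put*
$$I(\chi)=\int_0^T\big(\kappa(\gamma')\chi^2-(n-1)\chi'^2\big)\,ds.$$

*(a) If $\gamma$ maximises $L$ between its endpoints and $\chi(0)=0$, then $I(\chi)\le0$.*

*(b) Let $(t,u_0)$ be initial data at $\gamma(0)$ with $\theta(Z)\le-\beta$ a.e. on $\{t>0\}$, where $\beta\in\mathbb R$. If $\gamma$ maximises $u_0(c(0))+L(c)$ among curves $c$ from $\Sigma$ to $\gamma(T)$, then $\beta\chi(0)^2+I(\chi)\le0$.*

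*Maximality is needed only among piecewise $C^1$ timelike curves in a neighbourhood of $\gamma$.*

Part (a) has two immediate consequences.

* If $\mathrm{Ric}(X,X)\ge(n-1)k|X|^2$ for timelike $X$, with $k>0$, then timelike maximisers have length at most $\pi/\sqrt k$.
* If $\kappa(\gamma')\ge0$ along a complete timelike line, then $\kappa(\gamma')\equiv0$. This is the timelike focusing step of the Hawking–Penrose theorem, with no non-branching assumption.

**What is not proved.** The proof needs $\alpha>0$, so merely continuous metrics are not covered. Maximisers of Hölder metrics can change causal character [KS], and I do not know whether the energy conditions alone exclude infinite blueshift. The constant in Theorem B is $n-1$, whereas the smooth constant is $n-2$.

**Method.** We do not mollify the metric. We smooth the time separation $u$ by solving
$$\operatorname{div}X=\frac{u-v}{\ell^2},\qquad X=-\frac{\nabla v}{|dv|^2},\qquad \ell\approx\varepsilon\chi .$$
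This equation is elliptic near $\gamma$. Hölder continuity of $g$ makes $X$ continuous, and $g\in H^1$ gives $X\in H^1$. So the Ricci distribution can be evaluated on $X$. The resulting lower bound for $|dv|$ contains the index form at order $\varepsilon^2$.

Several ideas come from earlier work. Ellipticity of $p$-d'Alembertians was combined with a Bochner formula in [BGMOS]. Bochner's inequality was used for Riemannian $C^0\cap H^1$ metrics in [MR]. Expressing a Ricci bound as a gradient estimate for a smoothing operator goes back to Bakry and Émery. Approaching null geometry through timelike geodesics follows [Mc, BGG].

## 2. Maximisers

Part (a) of the next lemma is a variant of a result of [LLS], where the exponent is $\alpha/4$.

**Lemma 1.** *(a) A maximiser, parametrised by a temporal coordinate, is $C^{1,\alpha/2}$ with locally uniform bounds.*

*(b) Suppose a nonconstant curve $\gamma$ maximises $u_0(c(0))+L(c)$ among causal curves from $\{t=0\}$ to its endpoint. Here $t\in C^{1,\alpha}$ is temporal and $u_0$ is Lipschitz. Then the initial tangent of $\gamma$ is timelike. If $u_0$ is $C^1$ near $\gamma(0)$, the initial unit tangent is $Z$.*

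*Proof.* (a) Work in a small convex chart with $x^0$ temporal, so that $\dot\gamma^0=1$ and $\dot\gamma$ is bounded. Let $J$ be a parameter interval of length $h$. Let $\bar V$ be the mean of $\dot\gamma$ on $J$, and let $Q$ be the quadratic form $-g$ frozen at a point of $\gamma(J)$. The vector $\dot\gamma-\bar V$ lies in $\ker dx^0$, where $Q$ is negative definite. By Cauchy–Schwarz,
$$\Big(\frac{L(\gamma|_J)}h\Big)^2\le\frac1h\int_JQ(\dot\gamma)+Ch^\alpha\le Q(\bar V)-\frac ch\int_J\|\dot\gamma-\bar V\|^2+Ch^\alpha .$$
The left side is at least $Q(\bar V)-Ch^\alpha$. This is trivial if that number is nonpositive. Otherwise the chord is timelike and is a competitor. Hence $h^{-1}\int_J\|\dot\gamma-\bar V\|^2\le Ch^\alpha$, and Campanato's criterion gives (a).

(b) Take $x^0=t$ and $V=\dot\gamma(0)$. Let $W$ be timelike with $W^0=1$. Replace $\gamma|_{[0,h]}$ by the segment from $\gamma(0)+h(V-W)$ to $\gamma(h)$. Letting $h\to0$ gives $|W|\le|V|+C\|V-W\|$.

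If $V$ were null, moving $W$ a distance $\delta$ from $V$ into the cone would give $c\sqrt\delta\le C\delta$, which is false for small $\delta$. If $u_0$ is $C^1$, the same comparison gives $du_0(V-W)+|W|\le|V|$. Differentiating at $W=V$ yields $-g(V/|V|,\cdot)=du_0$ on $\ker dt$. ∎

Thus a maximiser on a compact interval that starts timelike either is timelike throughout or has a first null tangent. In the second case its initial part, parametrised by proper time, has infinite blueshift.

**Lemma 2.** *Assume* (R). *Along timelike maximisers, $\log(-g(\gamma',\mathcal T))$ is Lipschitz in background arclength, uniformly on compact subsets of $M$. Here $\gamma'$ is an affine tangent and $\mathcal T$ is future directed. In particular, maximisers do not have infinite blueshift.*

*Proof.* Use a small chart with $\mathcal T=\partial_0$ and $x^0$ temporal, so that $\partial_0g$ is bounded. Write $\gamma(t)=(t,x(t))$ and $E=-g(\dot\gamma,\partial_0)/|\dot\gamma|$. This is comparable to $1/|\dot\gamma|$.

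For $\phi\in C^1_c$, compare $\gamma$ with $(t+\delta\phi(t),x(t))$ for both signs of $\delta$. Letting $\delta\to0$ gives $|\int\phi'E\,dt|\le C\int|\phi|E\,dt$. Hence $|E'|\le CE$. ∎

## 3. Two analytic lemmas

Geometric integrals are taken with respect to $d\mathrm{vol}_g=\mu\,dx$.

**Lemma 3 (Bochner inequality).** *Let $v\in C^1\cap H^2_{\rm loc}$ be temporal on an open set. Put*
$$\varphi=1/|dv|,\qquad X=-\varphi^2\nabla v,\qquad f=\operatorname{div}X,\qquad G=g^{-1}+2\varphi^{-2}X\otimes X .$$
*Then $|X|=\varphi$, $X(v)=1$, and $G$ is positive definite. Suppose $X$ takes values in $\mathcal O$, where $\mathrm{Ric}\ge\kappa$. Then for all $0\le\psi\in C^0_c\cap H^1$,*
$$\int\varphi\,G(d\varphi,d\psi)+\int\psi\Big(\frac{f^2}{n-1}+\kappa(X)-\frac{2|f\,X(\varphi)|}{\varphi}\Big)\le\int f\operatorname{div}(\psi X).\tag{2}$$

*Proof.* For smooth $g,X,\psi$, integration by parts gives
$$\int\psi\,\mathrm{Ric}(X,X)=\int\Big(\operatorname{div}(\psi X)\operatorname{div}X-d\psi(\nabla_XX)-\psi\,\nabla_aX^b\nabla_bX^a\Big).\tag{3}$$
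Since $\mathrm{Ric}=\partial\Gamma+\Gamma\Gamma$, the left side is defined by one integration by parts whenever $g,X,\psi\in C^0\cap H^1$. Both sides are continuous under simultaneous uniform and $H^1$ convergence, so (3) persists. Approximating $X$ and $\psi\mu$ by smooth objects shows that the left side is at least $\int\psi\,\kappa(X)$.

At almost every point, take an orthonormal frame with $e_0=X/\varphi$. Put $S_{ab}=g(\nabla_{e_a}X,e_b)$, $\varphi_a=e_a(\varphi)$ and $X_a=g(X,e_a)$. Differentiating $g(X,X)=-\varphi^2$ gives $S_{a0}=-\varphi_a$. Symmetry of $\nabla^2v$ gives
$$S_{ab}-S_{ba}=2\varphi^{-1}(\varphi_aX_b-\varphi_bX_a).$$
So $S_{0i}=\varphi_i$ and $S_{ij}=S_{ji}$ for $i,j\ge1$. It follows that $\nabla_XX=\varphi\,G(d\varphi,\cdot)$ and $f=\varphi_0+\sum S_{ii}$. Moreover,
$$\nabla_aX^b\nabla_bX^a=\varphi_0^2+2\sum\varphi_i^2+\sum S_{ij}^2\ge\frac{(f-\varphi_0)^2}{n-1}\ge\frac{f^2}{n-1}-2|f\varphi_0| .$$
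Substituting in (3) proves (2). ∎

Inequality (2) is tensorial. It can therefore be used in charts of class $C^{1,\alpha}\cap H^2$, which also preserve the regularity class of $g$.

We next record an Agmon-type estimate. Let
$$\omega(x)=\big(e^{-\eta\|x\|}-e^{-\eta\rho}\big)_+,\qquad\text{so that}\qquad\|\partial\omega\|\le\eta(\omega+e^{-\eta\rho}).\tag{4}$$
Let $A$ be symmetric, bounded and uniformly positive, and let $m\ge c>0$. The identity
$$A\partial y\cdot\partial(\omega^2y)=A\partial(\omega y)\cdot\partial(\omega y)-y^2A\partial\omega\cdot\partial\omega$$
shows that, for all small $\eta>0$,
$$\int\big(A\partial y\cdot\partial(\omega^2y)+m\,\omega^2y^2\big)\,dx\ge c_1\|\omega y\|_{H^1}^2-Ce^{-2\eta\rho}\int y^2\,dx .\tag{5}$$
The domain is the ball $B_\rho$ or its intersection with a half-space. The constants $c_1,C$ do not depend on $\eta$ or $\rho$.

Let $D$ be $\mathbb R^n$ or $\{x^0>0\}$. Let $\sigma\in(0,1)$, and let $\ell:\mathbb R^n\to(0,1]$ satisfy $\inf\ell>0$. Define
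$$[F]_*=\sup_{x\in D}\ell(x)^\sigma[F]_{C^{0,\sigma}(D\cap B(x,\ell(x)))},\qquad\|z\|_*=\sup\frac{|z|}\ell+\sup\|\partial z\|+[\partial z]_* .$$

**Lemma 4.** *Let $A$ be symmetric, uniformly positive and bounded in $C^{0,\sigma}$. Let $\mu$ lie between two positive constants. Let $F\in C^{0,\sigma}$ and $F_0\in L^\infty$ have bounded support. If the Lipschitz constant of $\ell$ is small enough, the solution $z\in H_0^1(D)$ of*
$$-\partial_a(A^{ab}\partial_bz)+\mu\ell^{-2}z=\partial_aF^a+\ell^{-2}F_0$$
*satisfies $\|z\|_*\le C\big([F]_*+\sup|F_0|/\ell\big)$. The constant $C$ and the smallness threshold depend only on $n$, $\sigma$ and the bounds for $A$ and $\mu$.*

*Proof.* The solution exists by Lax–Milgram. Extend it by zero. Put $\Delta=[F]_*+\sup|F_0|/\ell$. For $x_0\in\mathbb R^n$ let $\ell_0=\ell(x_0)$ and $\hat z(x)=z(x_0+\ell_0x)/\ell_0$. Let
$$\mathcal M=\sup_{x_0}\|\hat z\|_{L^2(B_1)},$$
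which is finite because $\inf\ell>0$.

Fix $\eta$ as in (5) and a large $\rho$. If the Lipschitz constant of $\ell$ is at most $1/(2\rho)$, then $\ell/\ell_0\in[\frac12,2]$ on the rescaled ball $B_\rho$. There $\hat z$ solves a uniformly elliptic equation whose zeroth-order coefficient is comparable to $1$. After subtracting a constant from $F$, its data are bounded by $C_\rho\Delta$.

Test with $\omega^2\hat z$, use (5), and cover $B_\rho$ by $C\rho^n$ small balls. This gives
$$\mathcal M^2\le C\rho^ne^{-2\eta\rho}\mathcal M^2+C_\rho\Delta^2 .$$
For $\rho$ large, $\mathcal M\le C\Delta$. Now apply to each $\hat z$ the local $L^\infty$ and $C^{1,\sigma}$ estimates for divergence-form equations, in the interior and at a flat Dirichlet boundary [GiT, Theorems 8.17, 8.25, 8.32 and Corollary 8.36]. ∎

## 4. Proof of Theorem C

### Step 0. Reductions

The curve $\gamma$ is injective, since a timelike loop could be repeated to increase the length. By Lemma 1 it is $C^{1,\alpha/2}$.

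Choose a chart around $\gamma$ in which $dx^0(\gamma')>0$. In case (b), arrange that $x^0=t$ near $\gamma(0)$. To obtain such a chart, take a $C^1$ chart with these properties that straightens $\gamma$, approximate it in $C^1$ by a smooth one, and restore $x^0=t$ near $\gamma(0)$ with a cutoff. The chart is $C^{1,\alpha}\cap H^2$ for type (I), and smooth otherwise. Shrink its domain so that $\gamma$ is maximal in it.

Replacing $\chi$ by $|\chi|$ and using density, we may assume that $\chi(s)$ is the restriction to $\gamma$ of a smooth, nonnegative, compactly supported function of $x^0$. We call that function $\chi$ as well. We may also assume that $\chi(s)=0$ for $s\ge s_1$, where $s_1<T$.

* In case (a), assume also that $\chi(s)=0$ for $s\le s_0$, where $s_0>0$. Put $D=\mathbb R^n$ and $\beta'=0$.
* In case (b), put $s_0=0$ and $D=\{x^0>0\}$. Normalise $u_0(\gamma(0))=0$ and fix any $\beta'<\beta$.

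It suffices to prove $\beta'\chi(0)^2+I(\chi)\le0$.

### Step 1. The time separation near $\gamma$

In case (a), let $u(x)$ be the supremum of $L(c)$ over piecewise $C^1$ timelike curves in the chart from $\gamma(0)$ to $x$. In case (b), take the supremum of $u_0(c(0))+L(c)$ over such curves from $\Sigma$ to $x$. Then $u$ is lower semicontinuous and $u(\gamma(s))=s$. Along any $C^1$ timelike curve, $u$ increases by at least the length.

Put $p(s)=-g(\gamma'(s),\cdot)$ and $\sigma=\alpha/(4+\alpha)$. We claim that, for $s\in[s_0,s_1]$ and $x\in D$ with $d=\|x-\gamma(s)\|$ small,
$$u(x)=s+p(s)(x-\gamma(s))+O(d^{1+\sigma}).\tag{6}$$

Let $h=d^{4/(4+\alpha)}$, so that $h^{1+\alpha/2}=d^2/h=d^{1+\sigma}$. The segment from $x$ to $\gamma(s+h)$ has displacement $h\gamma'(s)-(x-\gamma(s))+O(h^{1+\alpha/2})$. Along it, $g=g(\gamma(s))+O(h^\alpha)$. So it is timelike and has length
$$h-p(s)(x-\gamma(s))+O(h^{1+\alpha/2}+d^2/h).$$
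Since $u(\gamma(s+h))=s+h$, this gives the upper bound in (6). If $s\ge h$, the segment from $\gamma(s-h)$ to $x$ gives the lower bound in the same way.

If $s<h$, we are in case (b). Use the segment in direction $\gamma'(0)$ from a point $x'\in\Sigma$ to $x$. By Lemma 1(b), $p(0)=du_0$ on $T_{\gamma(0)}\Sigma$. Therefore
$$u(x)\ge p(0)(x-\gamma(0))-Ch^{1+\alpha}\ge s+p(s)(x-\gamma(s))-Ch^{1+\alpha/2}.$$
This proves (6). The same segments show that $u\ge u_0-Cx^0$ in $D$ near $\gamma(0)$.

Whitney's extension theorem gives $U\in C^{1,\sigma}(\mathbb R^n)$ with $U(\gamma(s))=s$ and $dU(\gamma(s))=p(s)$. In case (b) we can also require $U=u_0$ on $\Sigma$ near $\gamma(0)$. To do so, prescribe on $\Sigma$ the jet of $\bar u=u_0+c\,x^0$, with $c$ chosen so that $d\bar u(\gamma(0))=p(0)$. The prescribed value and gradient at $\gamma(s)$ differ from those of $\bar u$ by $O(s^{1+\alpha/2})$ and $O(s^{\alpha/2})$. The distance from $\gamma(s)$ to $\Sigma$ is comparable to $s$, so Whitney's conditions hold.

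By (6),
$$|u-U|\le Cd^{1+\sigma}.\tag{7}$$

Finally, let $Y\in C^0\cap H^1$ be future timelike, and let $0\le\psi\in C^0_c\cap H^1$ be supported in $D$ near $\gamma([s_0,s_1])$. Then
$$\int u\operatorname{div}(\psi Y)\le-\int\psi|Y|.\tag{8}$$
For smooth $Y$ and $\psi\mu$, this follows from the growth of $u$ along the flow of $Y$. The general case follows by approximation, since $u$ is bounded there.

### Step 2. Elliptic smoothing

For small $\varepsilon>0$ put
$$\ell=\varepsilon(\chi+\varepsilon),\qquad\rho=(\log\varepsilon)^2,\qquad U_\varepsilon=U+\beta'\ell^2,$$
$$\Omega=D\cap\bigcup_{s\in[s_0,s_1]}B\big(\gamma(s),\,2\rho\,\ell(\gamma(s))\big).$$
Unless stated otherwise, $o(1)$ refers to $\varepsilon\to0$ and is uniform in $s$. The Lipschitz constant of $\ell$ is $O(\varepsilon)$, so $\ell=(1+o(1))\,\ell(\gamma(s))$ on each of these balls. By (7),
$$\sup_\Omega|u-U_\varepsilon|/\ell\le C\rho^{1+\sigma}\varepsilon^\sigma+C\varepsilon=o(1).\tag{9}$$

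For timelike covectors $p$ let $\mathbf X(x,p)=-g^{-1}p/|p|^2$. Then
$$-\frac{\partial\mathbf X^a}{\partial p_b}=\frac1{|p|^2}\Big(g^{ab}+\frac{2p^ap^b}{|p|^2}\Big)$$
is positive definite. On a fixed neighbourhood of $\gamma$, and for small $\xi$, Taylor expansion gives
$$\mu\,\mathbf X(x,dU_\varepsilon+\xi)=E(x)-A(x)\xi+R(x,\xi).$$
Here $A$ is symmetric and uniformly positive, and $R$ vanishes to second order at $\xi=0$. The functions $E$, $A$, $R$ and each $\xi$-derivative of $R$ are bounded in $C^{0,\sigma}$ with respect to $x$, uniformly in $\varepsilon$.

Fix a cutoff equal to $1$ near $\gamma$. Use it to extend $E$ and $R$ by zero, $A$ by the identity, and $\mu$ by $1$. We solve
$$-\partial(A\partial z)+\mu\ell^{-2}z=-\partial\big(E+R(\cdot,\partial z)\big)+\mu\ell^{-2}(u-U_\varepsilon)1_\Omega\quad\text{in }D,\qquad z|_{\partial D}=0 .$$
We have $[E]_*=O(\varepsilon^\sigma)$. For $z,\tilde z$ of small norm,
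$$[R(\cdot,\partial z)-R(\cdot,\partial\tilde z)]_*\le C(\|z\|_*+\|\tilde z\|_*)\,\|z-\tilde z\|_* .$$
Lemma 4, (9) and the contraction principle give a solution with
$$\|z\|_*=o(1).\tag{10}$$

Put $v=U_\varepsilon+z$, and define $X,\varphi,f,G$ as in Lemma 3. On the ball about $\gamma(s)$ we have $X=\gamma'(s)+o(1)$. So on $\Omega$ the field $X$ takes values in $\mathcal O$, and
$$\varphi=1+o(1),\qquad f=\operatorname{div}X=\frac{u-v}{\ell^2},\qquad\ell f=o(1).\tag{11}$$
In case (b), $v-u_0=\beta'\ell^2$ is constant on $\Sigma$ near $\gamma(0)$.

The function $v$ is locally $H^2$ in $\Omega$, up to the flat boundary. Indeed, $\mu X$ is a smooth function of $(g,dv)$ and is uniformly monotone in $dv$ on the relevant range. Also $g\in H^1$, and $f$ is bounded for fixed $\varepsilon$. Difference quotients therefore give all interior second derivatives in $L^2$. At the boundary, tangential difference quotients of $v-u_0$ give $\partial_i\,dv\in L^2$ for $i\ge1$. The equation then gives $\mu X^0\in H^1$. Since $\partial\mathbf X^0/\partial p_0<0$, the implicit function theorem gives $\partial_0v\in H^1$.

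We will not need any $H^2$ bound that is uniform in $\varepsilon$.

### Step 3. A differential inequality for $\varphi$

Let $0\le\psi\in C^0_c(\Omega)\cap H^1$. By (11), (8) and $X(v)=1$,
$$\int f\operatorname{div}(\psi X)=\int(u-v)\operatorname{div}\frac{\psi X}{\ell^2}+\int2\psi f\frac{X(\ell)}\ell\le-\int\psi\frac{\varphi-1}{\ell^2}+\int2\psi f\frac{X(\ell)}\ell .$$
Insert this in (2), and use $2fa-f^2/(n-1)\le(n-1)a^2$ with $a=X(\ell)/\ell$. We obtain
$$\int\varphi\,G(d\varphi,d\psi)+\int\frac\psi{\ell^2}\Big(\varphi-1+\ell^2\kappa(X)-(n-1)X(\ell)^2\Big)\le C\int\psi|f|\,\|d\varphi\| .$$

Fix $s\in[s_0,s_1]$. Put $\ell_0=\ell(\gamma(s))$ and
$$q(s)=\kappa(\gamma'(s))\chi(s)^2-(n-1)\chi'(s)^2 .$$
On the ball about $\gamma(s)$,
$$\ell^2\kappa(X)-(n-1)X(\ell)^2=\varepsilon^2\big(q(s)+o(1)\big).$$
So there is a constant $\varphi_*=1-\varepsilon^2q(s)+o(\varepsilon^2)$ such that, for $\psi$ supported in that ball,
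$$\int\varphi\,G(d\varphi,d\psi)+\int\psi\,\frac{\varphi-\varphi_*}{\ell^2}\le\frac{o(1)}{\ell_0}\int\psi\,\|d\varphi\|.\tag{12}$$

We want to take
$$\psi=\omega^2y,\qquad y=(\varphi-\varphi_*)_+,$$
where $\omega$ is the weight (4) in the variable $\hat x=(x-\gamma(s))/\ell_0$. If the support of $\omega$ misses $\partial D$, this choice is admissible. The next step treats the other case.

### Step 4. The boundary

We claim that (12) holds for $\psi=\omega^2y$ after adding to its right side the term
$$\frac C{\ell_0}\int_{\partial D\cap\operatorname{supp}\omega}y^2\big((\eta+\ell_0)\,\omega^2+e^{-2\eta\rho}\big),\tag{13}$$
with $C$ independent of $\varepsilon$ and $\eta\le1$.

Keep $\varepsilon$ fixed and small. Apply (12) to $\psi\cdot\min\{1,(t/\delta-1)_+\}$ and let $\delta\to0$. Write
$$\langle F\rangle_\delta=\frac1\delta\int_{\delta<t<2\delta}\psi F .$$
Since $\varphi\,G(d\varphi,\cdot)=\nabla_XX$, the only extra term on the left is
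$$\langle dt(\nabla_XX)\rangle_\delta=\langle X(t)f-B(X)\rangle_\delta .$$
We must bound this from below. In coordinates,
$$B(V)=V^0\partial_iV^i-V^i\partial_iV^0+\Gamma*V*V,\tag{14}$$
where $i\ge1$ and the last term is linear in $\Gamma$ and quadratic in $V$. Only tangential derivatives of $V$ occur.

For $\lambda$ near $1$, let $Z_\lambda$ be the future timelike field with $|Z_\lambda|=\lambda$ and $-g(Z_\lambda,\cdot)=\lambda^2du_0$ on $\ker dt$. It is a smooth function of $(g,du_0,\lambda)$, and $Z_1=Z$. Put $\tilde X(x)=Z_{\varphi(x)}(x)$. Since $v-u_0$ is constant on $\Sigma$, the field $W=X-\tilde X\in C^0\cap H^1$ vanishes on $\Sigma$.

Expand $B(X)-B(\tilde X)$ using (14), and integrate by parts the terms containing $\partial_iW$. For some $H\in L^2$ independent of $\delta$, with all integrals restricted to the ball, this gives
$$|\langle B(X)-B(\tilde X)\rangle_\delta|\le\frac1\delta\int_{0<t<2\delta}\|W\|H\le C\,\|\partial_0W\|_{L^2(0<t<2\delta)}\|H\|_{L^2(0<t<2\delta)}\longrightarrow0 .$$

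By the chain rule,
$$B(\tilde X)=B(Z_\lambda)\big|_{\lambda=\varphi}+b^i(x,\varphi)\,\partial_i\varphi,\qquad b^i=Z_\lambda^0\,\partial_\lambda Z_\lambda^i-Z_\lambda^i\,\partial_\lambda Z_\lambda^0 .$$
We have $\theta(Z_\lambda)\le-\beta+C|\lambda-1|$ a.e. For type (I) this holds because $Z_\lambda=\lambda N$. For type (II) it holds because $\Gamma$ is bounded and $Z_\lambda$, $\partial_\lambda Z_\lambda$ are Lipschitz in $x$.

On the other hand, $u\ge u_0-Ct$, and $v=u_0+\beta'\ell^2$ on $\Sigma$. So (11) gives $\liminf_{t\to0}f\ge-\beta'$ uniformly. Since $\beta'<\beta$ and $\varphi=1+o(1)$, it follows that
$$X(t)f-B(Z_\lambda)\big|_{\lambda=\varphi}\ge0\qquad\text{for small }t>0 .$$

It remains to estimate $\langle b^i\partial_i\varphi\rangle_\delta$. For type (I), $b^i=0$. For type (II), put
$$\Phi^i(x,y)=\int_0^y\mu(x)\,b^i(x,\varphi_*+\tau)\,\tau\,d\tau .$$
Both $\Phi^i$ and its partial $x$-derivatives are $O(y^2)$. Moreover,
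$$\mu\,y\,b^i\partial_i\varphi=\partial_i\big[\Phi^i(x,y(x))\big]-(\partial_{x^i}\Phi^i)(x,y(x)).$$
A tangential integration by parts gives
$$|\langle b^i\partial_i\varphi\rangle_\delta|\le\frac C\delta\int_{\delta<t<2\delta}y^2\big(\omega\|\partial_x\omega\|+\omega^2\big).$$
By (4) and the continuity of $y$, the upper limit as $\delta\to0$ is bounded by (13). This proves the claim.

### Step 5. A pointwise bound

Take $\psi=\omega^2y$ in (12), including (13) if necessary, and rescale to the variable $\hat x$. Inequality (5) applies to the left side.

On the right side use $\omega\|\partial y\|\le\|\partial(\omega y)\|+y\|\partial\omega\|$, and the trace inequality $\int_{\partial D}(\omega y)^2\le\|\omega y\|_{H^1}^2$. Since $y$ is bounded, we get
$$c_1\|\omega y\|^2_{H^1}\le\big(C\eta+o(1)\big)\|\omega y\|^2_{H^1}+C\rho^ne^{-2\eta\rho}.$$
Fix $\eta$ small, independently of $\varepsilon$. Then the integral of $y^2$ over the part of the rescaled unit ball in $D$ is at most $C\rho^ne^{-2\eta\rho}$. As $\rho=(\log\varepsilon)^2$, this is smaller than every power of $\varepsilon$.

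By (10), $y$ is uniformly $C^{0,\sigma}$ on that set. Hence $y(\gamma(s))^{2+n/\sigma}\le C\rho^ne^{-2\eta\rho}$, and so $y(\gamma(s))=o(\varepsilon^2)$. We have shown that
$$\varphi(\gamma(s))\le1-\varepsilon^2q(s)+o(\varepsilon^2)\qquad\text{uniformly for }s\in[s_0,s_1].\tag{15}$$

### Step 6. Conclusion

The reverse Cauchy–Schwarz inequality gives $dv(\gamma')\ge|dv|=1/\varphi$. Integrating and using (15),
$$v(\gamma(s_1))-v(\gamma(s_0))\ge s_1-s_0+\varepsilon^2I(\chi)-o(\varepsilon^2).\tag{16}$$

On $\gamma$ we have $v=s+\beta'\ell^2+z$. At an endpoint where $\chi=0$ we have $\ell=\varepsilon^2$, so (10) gives $v=s+o(\varepsilon^2)$ there. At $s_0=0$ in case (b) we have $z=0$, so $v=\beta'\varepsilon^2\chi(0)^2+o(\varepsilon^2)$.

In both cases the left side of (16) equals $s_1-s_0-\beta'\varepsilon^2\chi(0)^2+o(\varepsilon^2)$. Cancel $s_1-s_0$, divide by $\varepsilon^2$ and let $\varepsilon\to0$. This gives $\beta'\chi(0)^2+I(\chi)\le0$. ∎

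## 5. The singularity theorems

We use the following causality theory for continuous metrics with a Cauchy hypersurface $\mathcal S$ [S].

* The causal curves between two compact sets form a compact family, up to reparametrisation, and $L$ is upper semicontinuous on it.
* No future or past inextendible causal curve stays in a compact set.
* The flow of a complete smooth timelike field gives a homeomorphism $M\cong\mathbb R\times\mathcal S$.

### Proof of Theorem A

Suppose a causal curve from $\Sigma$ to a point $q$ has length greater than $(n-1)/\beta$.

The set $J^-(q)\cap\Sigma$ is compact. Otherwise the limit curve theorem would give a past inextendible causal curve from $q$ that never crosses to the past of $\Sigma$. This is impossible for a spacelike Cauchy hypersurface.

So there is a maximiser $\gamma$ from $\Sigma$ to $q$, and $L(\gamma)>(n-1)/\beta$. By Lemma 1 it is $C^1$ and starts in the direction $N$.

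Let $T$ be the length of any compact initial subarc on which $\gamma$ is timelike. Theorem C(b) with $\kappa=0$ and $\chi=1-s/T$ gives $\beta\le(n-1)/T$. Hence $\gamma$ has a first null tangent, reached at a proper time $b\le(n-1)/\beta$. This is alternative 2. Under (R), Lemma 2 excludes it. ∎

### Proof of Theorem B

Assume that no maximiser has infinite blueshift. Under (R) this is automatic. We prove alternative 1.

Let $\Sigma_0=\{t=0,\ |r|\le r_0\}$ be a compact collar of $S$ inside the neighbourhood where the trapping hypothesis holds. For $j\in\mathbb N$ define
$$w_j(q)=\max\big\{-j|r(c(0))|+L(c):\ c\text{ causal from }\Sigma_0\text{ to }q\big\},$$
with $w_j(q)=-\infty$ if there is no such curve. This function is upper semicontinuous.

Fix a compact set $\mathcal K\subset TM\setminus0$ and a number $\lambda_1>(n-1)/\beta$. Let $\mathcal C\subset M$ be a compact set containing $\Sigma_0$ and the projection of $\mathcal K$.

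**Maximisers that leave $\mathcal C$.** Consider the line $\mathbb R\times\{x\}$ through a point of $S$. Its far future lies in $I^+(S)$. Its far past lies outside $J^+(\Sigma_0)$, since otherwise it would stay in a compact set. Because $\mathcal S$ is connected and noncompact, these two ends can be joined outside $\mathcal C$. So there is a compact path $P\subset M\setminus\mathcal C$ such that, for all $j$, $w_j=-\infty$ at one end and $w_j>0$ at the other.

Let $\Lambda$ bound the lengths of causal curves from $\Sigma_0$ to $P$, and take $j>(\Lambda+2)/r_0$. Suppose $q\in P$ and $w_j(q)>-2$. A curve realising $w_j(q)$ then starts where $|r|<r_0$. It starts timelike by Lemma 1(b), so by our assumption it is timelike up to and including its endpoint. Perturbing its last piece shows that $w_j$ is lower semicontinuous at $q$.

Thus $\max(w_j,-2)$ is continuous on $P$, and there is $q_j\in P$ with $w_j(q_j)=-1$. Let $\gamma_j$ be a corresponding unit-speed timelike maximiser, starting at $x_j$. Then
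$$1\le j|r(x_j)|=1+L(\gamma_j)\le1+\Lambda .$$
In particular $r(x_j)\ne0$. So $u_0=-j|r|$ is smooth near $x_j$, and $(t,u_0)$ are initial data of type (II).

**Their initial expansion.** With $\pm$ the sign of $r(x_j)$,
$$Z=w\,(N+e),\qquad w=\sqrt{1+j^2|Dr|^2},\qquad e=\pm\,j\,Dr/w .$$
Here $w=j|Dr|+O(1/j)$, and $e=\pm Dr/|Dr|+O(j^{-2})$ in the Lipschitz norm. By (1),
$$\theta(Z)=j\,\theta(k_\pm)+O(1/j)\le-j\beta+C/j .$$
Put $c_j(\lambda)=\gamma_j(\lambda/j)$. Then $|c_j'|=1/j$ and $c_j'(0)=k_\pm(x_j)+O(j^{-2})$.

**Focusing.** We claim that, for all large $j$, the velocity $c_j'$ lies outside $\mathcal K$ at some parameter value at most $\lambda_1$.

Suppose this fails for infinitely many $j$. Since $c_j$ ends outside $\mathcal C$, it is then defined on $[0,\lambda_1]$, with velocity in $\mathcal K$ there. Fix $\delta>0$ and apply the null energy condition to a compact neighbourhood of $\mathcal K$ in $TM\setminus0$. For large $j$ it gives $\mathrm{Ric}\ge-\delta j^2$ on a neighbourhood of $\gamma_j'([0,T])$, where $T=\lambda_1/j$.

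Theorem C(b) with $\chi=1-s/T$ yields
$$j\beta-\frac Cj-\frac{\delta j^2T}3\le\frac{n-1}T .$$
Divide by $j$ and let $j\to\infty$ to get $\beta-\delta\lambda_1/3\le(n-1)/\lambda_1$. For small $\delta$ this contradicts $\lambda_1>(n-1)/\beta$. The claim follows.

Now let $\mathcal K$ exhaust $TM\setminus0$ and let $\lambda_1$ decrease to $(n-1)/\beta$. At each stage choose $j$ so large that the claim holds and $(1+\Lambda)/j\to0$. Since $S$ is compact, a subsequence gives alternative 1.

**The limit curve.** Assume (R). By Lemma 2, the background lengths of the $c_m$ tend to infinity. Otherwise their velocities would stay in a compact subset of $TM\setminus0$ along a subsequence.

Parametrise the $c_m$ by background arclength $\varsigma$. By Lemmas 1 and 2, their directions and the functions $\log\|c_m'\|$ are locally bounded and equicontinuous. A subsequence therefore converges locally uniformly, together with these data.

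The limit is null, since $|c_m'|\to0$. It has infinite background length, so it is future inextendible. By Fatou's lemma its affine length is
$$b=\int_0^\infty\frac{d\varsigma}{\lim_m\|c_m'\|}\le\limsup b_m\le\frac{n-1}\beta .$$
In the affine parameter, $c_m\to c$ in $C^1_{\rm loc}([0,b))$.

If $g$ is locally Lipschitz, timelike maximisers parametrised proportionally to proper time solve the geodesic equation in Filippov's sense [LLS, Theorem 1.1]. The Filippov inclusion is upper semicontinuous with compact convex values. Its solutions are therefore closed under locally uniform convergence in $TM$ [F, §7]. Hence $c$ is an incomplete null geodesic. ∎
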